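\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{On the Law of Addition of Random Matrices\\ at Arbitrary Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The spectrum of $A+U^*BU$, with $U$ Haar distributed over the orthogonal, unitary or symplectic group ($\beta=1,2,4$), has an analogue for every $\beta>0$. Its law is defined through Bessel functions, and it is an old conjecture that this law is non-negative. We prove, for all $\beta>0$ and all matrix orders $n$, that the law of each individual eigenvalue is non-negative, and we realize it by an explicit Markov chain. We deduce a law of addition valid whenever $n\beta/2\to\gamma\in[0,\infty]$, without moment conditions. For $\gamma=\infty$ the limit is the free convolution. For $0<\gamma<\infty$ the result proves the conjectured positivity of the high temperature convolution. Positivity of the joint law of all eigenvalues is not proved here.
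\end{abstract}

\section{Introduction}

This paper concerns the eigenvalues of the sum of two $n\times n$ matrices in general position. For Hermitian or real symmetric matrices rotated by a Haar distributed matrix, the normalized eigenvalue counting measure of the sum converges to the free convolution of the limiting measures of the terms. This is due to Voiculescu \cite{Vo} and Speicher \cite{Sp}. Pastur and Vasilchuk \cite{PV} proved it under a first moment condition and described the limit by a system of functional equations. The theory has since been carried down to the scale of individual eigenvalues \cite{BES,CL}.

The real, complex and quaternionic ensembles are the cases $\beta=1,2,4$ of models defined for every inverse temperature $\beta>0$. Addition also has a canonical extension to all $\beta$ (see \cite{GM,BCG} and Section 2). As $\beta\to0$ it becomes the addition of two lists of numbers matched at random. As $\beta\to\infty$ it becomes the finite free convolution of polynomials \cite{MSS,GM}. But there are no matrices behind it, and the ``law'' of the sum is known only as a distribution of total mass one.

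The assertion that this law is a probability measure is the \emph{positivity conjecture}. It is the continuous form of Stanley's conjecture on products of Jack polynomials \cite{St}, and the type $A$ case of a conjecture of R\"osler on Dunkl convolutions \cite{R03}; see also \cite{GM}. It is known for $\beta=1,2,4$, for $n=2$, and for special terms, such as rank one, Gaussian or radial ones \cite{R03}. Asymptotic results for general $\beta$ have therefore been stated for moments \cite{BCG}, or for sums of Gaussian and Laguerre ensembles \cite{KX}.

The same difficulty persists in the limit. When $n\beta/2\to\gamma\in(0,\infty)$, Benaych-Georges, Cuenca and Gorin \cite{BCG} and Mergny and Potters \cite{MP} found a convolution that interpolates between the classical and the free one. It was constructed as an operation on moment sequences, and both papers left open whether its result is a measure.

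We prove the positivity conjecture for every single eigenvalue, for all $n$, all $\beta$ and arbitrary spectra of the terms. To our knowledge, even the positivity of the mean density of eigenvalues was not known. This result suffices to settle the question of \cite{BCG,MP}, and to extend the law of addition of \cite{PV} to all temperatures.

The method is Gaussian elimination. If $A+U^*BU-z$ is reduced in the eigenbasis of $U^*BU$, then the spectra of the successive Schur complements form a Markov chain, and the number of negative pivots is the number of eigenvalues below $z$. This chain makes sense for every $\beta$. We show that it is monotone in $z$, and that it still computes the law of the $\beta$-sum.

Section 2 contains the definitions and the main results, Theorems \ref{th:1} and \ref{th:2}. They are proved in Sections 3 and 4. Section 5 gives properties of the limiting measure. In Section 6 we discuss related work and what remains open.

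\section{Model and Main Results}

Put $\theta=\beta/2$. For $a\in\R^n$ and a number $t$ we write $a+t=(a_1+t,\dots,a_n+t)$. We set
\[
m(\dd a)=m_n(\dd a)=\prod_{i<j}|a_i-a_j|^{2\theta}\,\dd a ,
\]
and denote by $\Sch$ the space of symmetric Schwartz functions on $\R^n$. Let $P_\lambda$ be the monic Jack polynomials with parameter $1/\theta$, and define $d_\lambda>0$ by $e^{x_1+\dots+x_n}=\sum d_\lambda P_\lambda(x)$. The \emph{Bessel function} is
\begin{equation}\label{J}
J(a,x)=\sum_\lambda d_\lambda\frac{P_\lambda(a)P_\lambda(x)}{P_\lambda(1^n)} .
\end{equation}
For $\beta=1,2,4$ it equals $\E\exp\mathrm{Re\,Tr}(\mathrm{diag}(x)U^*\mathrm{diag}(a)U)$. Hence the spectrum $c$ of $\mathrm{diag}(a)+U^*\mathrm{diag}(b)U$ satisfies
\begin{equation}\label{def}
\E J(c,x)=J(a,x)J(b,x).
\end{equation}

For general $\beta$, relation (\ref{def}) is the definition of the sum. We use it in two forms. First, comparing Taylor coefficients in $x$, it assigns an ``expectation'' $\M_{a,b}f$ to every symmetric polynomial $f(c)$. Second, for $g,h\in\Sch$ we define $g*h\in\Sch$ by
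\[
\widehat{g*h}=\hat g\,\hat h,\qquad \hat g(x)=\int J(a,ix)g(a)\,m(\dd a).
\]
If $a$ and $b$ are independent with laws $gm$ and $hm$, then the signed measure $(g*h)m$ is the law of the sum. The two forms are related by
\begin{equation}\label{two}
\int f\,(g*h)\,\dd m=\iint \M_{a,b}f\;g(a)h(b)\,m(\dd a)m(\dd b).
\end{equation}
The positivity conjecture states that $g*h\ge0$ whenever $g,h\ge0$.

We list the known facts that we need. For (i) see \cite[Ch.~VI]{Mac}, for (ii) see \cite{dJ,R99,BF}, and for (iii) see \cite{OO,An}. Statement (iv) is a classical property of Dirichlet averages (see \cite{CR,MP}). By \emph{Dirichlet weights} we mean a random point $w$ of the simplex $w_i>0$, $\sum w_i=1$, with density proportional to $\prod w_i^{\theta-1}$.

\begin{proposition}\label{pr:known}
\begin{enumerate}
\item[(i)] $P_\lambda(x_1,\dots,x_{n-1},0)$ equals $P_\lambda(x_1,\dots,x_{n-1})$ if $\lambda$ has fewer than $n$ parts, and vanishes otherwise. Let $e(x)=x_1\cdots x_n$. For an integer $\sigma\ge0$ we have $P_{(\sigma^n)}=e^\sigma$. By orthogonality on the torus, the coefficient of $P_{(\sigma^n)}$ in $P_\lambda P_\mu$ vanishes unless $P_\lambda(x)=e(x)^\sigma P_\mu(1/x)$.

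\item[(ii)] $J(a+t,x)=e^{t\sum x_i}J(a,x)$. The Dunkl operators
\[
D_i=\partial_i+\theta\sum_{j\ne i}\frac{1-s_{ij}}{a_i-a_j},
\]
where $s_{ij}$ exchanges $a_i$ and $a_j$, commute and are skew-symmetric with respect to $m$. For every symmetric polynomial $q$ we have $q(D)J(\cdot,x)=q(x)J(\cdot,x)$. The map $g\mapsto\hat g$ is a homeomorphism of $\Sch$. The Gaussian probability measure $\phi_tm$, $\phi_t(a)=c_te^{-|a|^2/2t}$, has $\hat\phi_t(x)=e^{-t|x|^2/2}$.

\item[(iii)] Let $w$ be Dirichlet weights, and let $\alpha'\in\R^{n-1}$ be the zeros of $\sum w_i/(\alpha_i-x)$. If $\mu$ has fewer than $n$ parts, then
\[
\E P_\mu(\alpha')/P_\mu(1^{n-1})=P_\mu(\alpha)/P_\mu(1^n).
\]

\item[(iv)] Let $X_a=\sum w_ia_i$ with Dirichlet weights $w$. Then $J(a,(x,0,\dots,0))=\E e^{xX_a}$, and for $z>\max a_i$
\begin{equation}\label{MK}
\E(z-X_a)^{-n\theta}=\prod_i(z-a_i)^{-\theta}.
\end{equation}
\end{enumerate}
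\end{proposition}

We now define the \emph{elimination chain}. Let $a\in\R^n$ have distinct entries, let $b$ be a real number, and draw Dirichlet weights $w$. Define the \emph{pivot} $p$ and the new spectrum $a'=(a'_1,\dots,a'_{n-1})$ by
\begin{equation}\label{step}
p=\sum_i w_i(a_i+b),\qquad
\sum_i\frac{w_i(a_i+b)}{a_i-x}=p\,\frac{\prod_j(a'_j-x)}{\prod_i(a_i-x)} .
\end{equation}
If $n\ge2$, then $p\ne0$ with probability 1, and the $a_j'$ are real and distinct (Proposition \ref{pr:step}). Given a vector $b\in\R^n$, we perform this step with $b_n,b_{n-1},\dots,b_1$ in turn, with independent weights. This produces $n$ pivots. We denote by $\nu(a,b)$ the number of negative pivots and by $\Pi(a,b)$ the product of all pivots.

\begin{theorem}\label{th:1}
Let $n\ge1$ and $\beta>0$. The elimination chain defines, for all $a,b\in\R^n$, random variables
\[
\min a_i+\min b_i\le\lambda_1(a,b)\le\dots\le\lambda_n(a,b)\le\max a_i+\max b_i
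\]
such that the following holds for all $g,h\in\Sch$.
\begin{enumerate}
\item[(i)] For every real $z$ and every bounded Borel function $\Phi$,
\begin{multline*}
\int\Phi\Big(\#\{i:c_i<z\},\prod_i(c_i-z)\Big)(g*h)(c)\,m(\dd c)\\
=\iint\E\Phi\big(\nu(a,b-z),\Pi(a,b-z)\big)\,g(a)h(b)\,m(\dd a)m(\dd b).
\end{multline*}
\item[(ii)] If $c_{(k)}$ is the $k$-th smallest entry of $c$ and $\psi$ is a bounded Borel function, then
\[
\int\psi(c_{(k)})(g*h)(c)\,m(\dd c)=\iint\E\psi(\lambda_k(a,b))\,g(a)h(b)\,m(\dd a)m(\dd b).
\]
In particular, the law of each eigenvalue of the sum is non-negative if $g,h\ge0$.
\item[(iii)] Let $\rho_{a,b}$ be the average over $k$ of the laws of $\lambda_k(a,b)$. For all $a,b$ and $j$,
\[
n^{-1}\M_{a,b}\sum_ic_i^j=\int x^j\rho_{a,b}(\dd x).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:2}
Let $\beta=\beta_n>0$ satisfy $n\beta_n/2\to\gamma\in[0,\infty]$. Assume that the normalized counting measures of $a^{(n)},b^{(n)}\in\R^n$ converge weakly to probability measures $N_1,N_2$. Then the normalized counting measure of the numbers $\lambda_k(a^{(n)},b^{(n)})$ converges weakly, with probability 1, to a non-random probability measure $N=N_1\boxplus_\gamma N_2$ that depends only on $N_1,N_2$ and $\gamma$.

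The operation $\boxplus_0$ is the classical convolution, and $\boxplus_\infty$ is the free convolution. If $0<\gamma<\infty$ and $N_1,N_2$ have compact supports, then $N$ is the unique compactly supported measure for which the system
\begin{equation}\label{sys}
\begin{aligned}
\E(z-Y_r)^{-\gamma}&=\exp\Big(-\gamma\int\log(z-\lambda)\,N_r(\dd\lambda)\Big),\quad r=1,2,\\
\E(z-Y_1-Y_2)^{-\gamma}&=\exp\Big(-\gamma\int\log(z-\lambda)\,N(\dd\lambda)\Big)
\end{aligned}
\end{equation}
holds for all large $z$, with independent bounded random variables $Y_1,Y_2$. For general $N_1,N_2$, the measure $N$ is the limit of the convolutions of their truncations.
\end{theorem}

\begin{remark}{\rm
We do not claim that the \emph{joint} law of $\lambda_1,\dots,\lambda_n$ is that of the sum. However, for each $z$ the law of $\#\{k:\lambda_k<z\}$ is determined by the laws of the individual $\lambda_k$. For $\beta=1,2,4$ it is thus the law of the counting function of $A+U^*BU$. In these cases Theorem \ref{th:2} gives the law of addition of \cite{PV} for non-random terms.}
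\end{remark}

\begin{remark}{\rm
Expanded in powers of $1/z$, system (\ref{sys}) defines the convolution of \cite{BCG,MP}. Theorem \ref{th:2} says that this convolution maps probability measures to probability measures. By \cite{CR}, $Y_r$ is the mean of a Dirichlet process with parameter $\gamma N_r$. Thus the sum of two independent bounded Dirichlet means with total mass $\gamma$ is again a Dirichlet mean with total mass $\gamma$.}
\end{remark}

\section{Positivity for Finite $n$}

We begin with the algebra of one step. Put $\kappa_n=1+\theta(n-1)$, and let $\mathrm{neg}$ denote the number of negative eigenvalues of a matrix.

\begin{proposition}\label{pr:step}
In (\ref{step}) let $n\ge2$, $p\ne0$, $A=\mathrm{diag}(a)$, $v=(\sqrt{w_i})_{i=1}^n$ and $G(x)=\sum w_i/(a_i-x)$.
\begin{enumerate}
\item[(i)] The $a'_j$ are real and distinct, and $\prod(a_i+b)=p\prod(a_j'+b)$. If no $a_i+b$ vanishes, then the numbers $(a'_j+b)^{-1}$ are the zeros of $\sum w_i/((a_i+b)^{-1}-x)$.
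\item[(ii)] For all real $x$ outside a finite set,
\begin{equation}\label{inertia}
\begin{aligned}
\one_{p<0}+\#\{a_j'<x\}&=\mathrm{neg}\big(A-x+(b+x)vv^T\big)\\
&=\#\{a_i<x\}+\one_{G(x)>-1/(b+x)}-\one_{x>-b}.
\end{aligned}
\end{equation}
\item[(iii)] The matrix $A$ is orthogonally equivalent to
\begin{equation}\label{rev}
\mathrm{diag}(a'_1,\dots,a'_{n-1},-b)+p\,\eta\eta^T,\qquad \eta=(\sqrt{y_1},\dots,\sqrt{y_{n-1}},1).
\end{equation}
For ordered $a$ and $a'$, the map $(a,w)\mapsto(a',p,y)$ is a bijection up to null sets, and
\begin{equation}\label{jac}
m_n(\dd a)\prod_i w_i^{\theta-1}\dd w=m_{n-1}(\dd a')\,|p|^{2\theta(n-1)}\dd p\prod_j y_j^{\theta-1}\dd y .
\end{equation}
\end{enumerate}
\end{proposition}

\textit{Proof.} Relative to the decomposition $v^\perp\oplus\R v$, the matrix $A-x+(b+x)vv^T$ has lower right entry $p$. Its Schur complement is $A'-x$, where $A'$ is real symmetric and independent of $x$. Its determinant is therefore
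\[
p\det(A'-x)=\det(A-x)\big(1+(b+x)G(x)\big).
\]
Comparison with (\ref{step}) shows that $a'$ is the spectrum of $A'$. The two formulas in (i) follow from (\ref{step}) by putting $x=-b$ and by the substitution $x\mapsto(x+b)^{-1}$. The second formula shows that the $(a'_j+b)^{-1}$ strictly interlace the $(a_i+b)^{-1}$, so they are distinct. If some $a_i=-b$, then $-b$ is one of the $a_j'$, and the same argument applies to the remaining entries.

The first equality in (ii) is the additivity of inertia. The second holds because a rank one perturbation changes $\mathrm{neg}$ by at most one, in a known direction, and does so exactly when the determinant changes sign.

Formula (\ref{rev}) is the block form of $A$ in a basis consisting of eigenvectors of $A'$ and of $v$. To prove (\ref{jac}) we may take $b=0$. Put $\alpha=1/a$ and $\alpha'=1/a'$. By (\ref{rev}), $A^{-1}$ is the matrix $\mathrm{diag}(\alpha')$ bordered by entries whose squares are $\xi_j=\alpha_j'^2y_j$, with corner entry $x=1/p+\sum y_j\alpha_j'$. The Dixon--Anderson change of variables \cite{An,FR} gives
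\[
m_n(\dd\alpha)\prod w_i^{\theta-1}\dd w=m_{n-1}(\dd\alpha')\,\dd x\prod\xi_j^{\theta-1}\dd\xi .
\]
(Both sides equal $|\Delta(\alpha)\Delta(\alpha')|\prod|\alpha_i-\alpha_j'|^{\theta-1}\dd\alpha\,\dd\alpha'$, where $\Delta$ is the Vandermonde determinant.) It remains to insert $m_n(\dd a)=|e(a)|^{2\kappa_n}m_n(\dd\alpha)$, the same relation for $a'$, $e(a)=p\,e(a')$ and $\dd x=\dd p/p^2$. $\blacksquare$

\medskip
To compare two chains we add to the state an integer counter $j$, which increases by one at each negative pivot. We encode the state $(a,j)$ by the function
\[
K(x)=j+\#\{i:a_i<x\}.
\]
If $a$ has $k$ entries, we attach to the $i$-th smallest one the weight $w_{j+i}$, with the index taken modulo $k$. The weights are exchangeable and independent of the past, so this does not change the law of the chain. We use this convention from now on.

\begin{lemma}\label{l:mon}
Run two chains with the same weights. If initially $K\ge\tilde K$, and if $b_i\le\tilde b_i$ for all $i$, then with probability 1 the final counters satisfy $j\ge\tilde j$.
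\end{lemma}

\textit{Proof.} The last step turns the counter into $K(-b_1)$, which is monotone as required. For any other step, (\ref{inertia}) gives
\begin{equation}\label{K}
K'(x)=K(x)+\one_{G(x)>-1/(b+x)}-\one_{x>-b}
\end{equation}
outside a finite set. By left continuity it suffices to prove $K'\ge\tilde K'$ outside a finite set. The middle expression in (\ref{inertia}) shows that $K'$ decreases when $b$ increases, so we may assume $b=\tilde b$.

If $K(x)>\tilde K(x)$, then $K'(x)\ge\tilde K'(x)$ by (\ref{K}). Suppose that $K(x)=\tilde K(x)=r$. Let a point $y$ travel from $x$ to $+\infty$, and then from $-\infty$ back to $x$. In both states the $l$-th entry met carries the weight $w_{r+l}$. Since $K\ge\tilde K$, the $l$-th entry of $a$ is met no later than the $l$-th entry of $\tilde a$. The function $1/(y-x)$ decreases along the whole route. Hence $G(x)\ge\tilde G(x)$, and (\ref{K}) gives the claim. $\blacksquare$

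\medskip
Starting the counter at $r$ increases the expectation of its final value by $r$. Therefore
\begin{equation}\label{shift}
\sup_x\big|\#\{a_i<x\}-\#\{\tilde a_i<x\}\big|\le r\quad\Longrightarrow\quad|\E\nu(a,b)-\E\nu(\tilde a,b)|\le r .
\end{equation}

We can now construct the eigenvalues. Arrange $a$ and $b$ in increasing order. By Lemma \ref{l:mon}, $\nu(a,b-z)$ is non-decreasing in $z$. We put
\[
\lambda_k(a,b)=\inf\{z\in\mathbb Q:\ \nu(a,b-z)\ge k\}.
\]
Then for every real $z$, with probability 1,
\begin{equation}\label{count}
\#\{\lambda_k<z\}\le\nu(a,b-z)\le\#\{\lambda_k\le z\}.
\end{equation}
If all $a_i+b$ have the same sign, then $p$ has this sign and $a'$ interlaces $a$. This gives the bounds on $\lambda_k$ in Theorem \ref{th:1}. Since $\nu(a+t,b-t)=\nu(a,b)$, Lemma \ref{l:mon} also gives
\begin{equation}\label{lip}
|\lambda_k(a,b)-\lambda_k(\tilde a,\tilde b)|\le\max_i|a_i-\tilde a_i|+\max_i|b_i-\tilde b_i| .
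\end{equation}
We use (\ref{lip}) to define $\lambda_k(a,b)$ when $a$ has equal entries.

The next lemma identifies the integer moments of $\Pi$.

\begin{lemma}\label{l:int}
For every integer $\sigma\ge0$ and every ordering of $b$,
\[
\E\,\Pi(a,b)^\sigma=\M_{a,b}\,e^\sigma .
\]
The right side is a polynomial of degree at most $\sigma$ in each $a_i$.
\end{lemma}

\textit{Proof.} Write $\Psi_n(a,b)=\M_{a,b}e^\sigma$. Compare the coefficients of $P_{(\sigma^n)}(x)$ in (\ref{def}). By (\ref{J}) and Proposition \ref{pr:known}(i), there are constants $k_\mu$ such that
\[
\Psi_n(a,b)=e(a)^\sigma\sum_{\mu\subset(\sigma^n)}k_\mu\frac{P_\mu(1/a)}{P_\mu(1^n)}P_\mu(b).
\]
This gives the bound on the degree. Taking $a=1^n$, we find $\sum k_\mu P_\mu(b)=\prod(1+b_i)^\sigma$. Hence the $k_\mu$ do not depend on $n$.

Suppose that $b_n=0$, and write $b'=(b_1,\dots,b_{n-1})$. Only partitions with fewer than $n$ parts then contribute. Propositions \ref{pr:known}(iii) and \ref{pr:step}(i) give
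\[
\Psi_n(a,b)=\E\,p^\sigma\Psi_{n-1}(a',b')
\]
if no $a_i$ vanishes. By (\ref{step}), the expression under the expectation is a polynomial in $a$ and $w$, so the identity holds for all $a$. Both sides are invariant under $(a,b)\mapsto(a+t,b-t)$, so it holds for every $b_n$. Induction on $n$ completes the proof. $\blacksquare$

\medskip
Integer moments do not determine the law of $\nu$. We therefore introduce two complex parameters $s,s'$, with $\sigma=s+s'$ and $\mathrm{Re}\,\sigma>-1$, and set
\begin{gather*}
F(a,b)=\E\,|\Pi(a,b)|^\sigma e^{i\pi(s-s')\nu(a,b)},\\
W_n(a)=\prod_j(1-ia_j)^{-s-\kappa_n}(1+ia_j)^{-s'-\kappa_n},\qquad V(b)=\prod_j(1-ib_j)^s(1+ib_j)^{s'} .
\end{gather*}
If $s,s'$ are positive integers, then $F=\M_{a,b}e^\sigma$ by Lemma \ref{l:int}. By a \emph{trigonometric polynomial} in $a$ we mean a Laurent polynomial in the variables $u_j=(1+ia_j)/(1-ia_j)$.

\begin{lemma}\label{l:rat}
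For every symmetric trigonometric polynomial $Q$,
\[
\int F(a,b)Q(a)W_n(a)\,m(\dd a)=C(s,s')V(b)Q^\sharp(b).
\]
Here $C=\prod_{k\le n}C_k$,
\[
C_k=\frac{e^{i\pi(s-s')/2}\,2^{-\sigma}\,\Gamma(\sigma+\kappa_k)}{\Gamma(s+\kappa_k)\Gamma(s'+\kappa_k)},
\]
and $Q^\sharp$ is a trigonometric polynomial whose coefficients are rational functions of $s,s'$. Their denominators are products of factors $s+t$ and $s'+t$ with real $t\ge1$.
\end{lemma}

\textit{Proof.} We integrate over the first step, using (\ref{jac}). Write $\kappa=\kappa_n$, $d=(a',-b_n)$ and $y_n=1$. By (\ref{rev}),
\begin{equation}\label{char}
\prod_j\frac{a_j-x}{d_j-x}=1+p\sum_j\frac{y_j}{d_j-x}=p\Big(r+\sum_jt_j\frac{1+d_jx}{d_j-x}\Big),
\end{equation}
where $t_j=y_j/(1+d_j^2)$ and $r=1/p+\sum t_jd_j$. Put $\tau=t_1+\dots+t_n$. At $x=i$ we obtain
\[
\prod_j\frac{1+ia_j}{1+id_j}=p\,(r+i\tau).
\]
By interlacing, $\sum(\arctan a_j-\arctan d_j)$ lies in $(0,\pi)$ if $p>0$, and in $(-\pi,0)$ if $p<0$. Thus, with principal branches,
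\[
|p|^\sigma e^{i\pi(s-s')\one_{p<0}}\,W_n(a)=W_n(d)\,|p|^{-2\kappa}(r-i\tau)^{-s-\kappa}(r+i\tau)^{-s'-\kappa}.
\]
The sign of the pivot has disappeared from the right side. Moreover, $|p|^{2\theta(n-1)-2\kappa}\dd p=\dd r$.

Now rescale $r,t_1,\dots,t_n$ by the factor $t_n=(1+b_n^2)^{-1}$, so that $t_n$ becomes 1. Up to a constant independent of $s,s'$, the first step then produces the function
\begin{equation}\label{one}
W_{n-1}(a')(1-ib_n)^s(1+ib_n)^{s'}\int\frac{Q(a)\prod_{j<n}t_j^{\theta-1}\dd t_j\,\dd r}{(r-i\tau)^{s+\kappa}(r+i\tau)^{s'+\kappa}},
\end{equation}
which is symmetric in $a'$ and is to be integrated against $F(a',b')m_{n-1}(\dd a')$.

Let $v_j=(1+id_j)/(1-id_j)$. By (\ref{char}), the $u_j$ are the roots $u$ of
\[
r+i\sum_jt_j\frac{v_j+u}{v_j-u}=0 .
\]
After clearing denominators, the leading coefficient is $r-i\tau$. Hence the elementary symmetric functions of the $u_j$ are polynomials in the $v_j$ and the $t_j/(r-i\tau)$. Those of the $u_j^{-1}$ are their complex conjugates. It follows that $Q(a)$ is a linear combination of terms
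\[
(r-i\tau)^{-l}(r+i\tau)^{-l'}\prod_{j<n}t_j^{\alpha_j},\qquad|\alpha|\le l+l',
\]
whose coefficients are trigonometric polynomials in $d$.

For such a term we use Cauchy's integral
\[
\int_\R(\tau+ir)^{-x}(\tau-ir)^{-y}\dd r=2\pi(2\tau)^{1-x-y}\frac{\Gamma(x+y-1)}{\Gamma(x)\Gamma(y)},
\]
and then Dirichlet's integral in $t_1,\dots,t_{n-1}$. Up to a constant independent of $s,s'$, the integral in (\ref{one}) becomes
\[
e^{i\pi(s-s')/2}\,2^{-\sigma}\,\frac{\Gamma(\sigma+\kappa+l+l'-|\alpha|)}{\Gamma(s+\kappa+l)\,\Gamma(s'+\kappa+l')} .
\]
This is $C_n$ times a rational function of the stated form. The lemma follows by induction on $n$; the last step is the same computation with no $t$-integration. Absolute convergence follows from the case $Q=1$, $s=s'\in\R$. $\blacksquare$

\medskip
Write $\langle F,g\otimes h\rangle=\iint F(a,b)g(a)h(b)\,m(\dd a)m(\dd b)$.

\begin{lemma}\label{l:wave}
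Let $\sigma\in i\R\setminus\{0\}$, $s-s'\in\R$ and $g,h\in\Sch$. Then $\int F(a,b)g(a)\,m(\dd a)$ is a continuous symmetric function of $b$. For every symmetric polynomial $q$,
\begin{equation}\label{wave}
\langle F,q(D)g\otimes h\rangle=\langle F,g\otimes q(D)h\rangle .
\end{equation}
\end{lemma}

\textit{Proof.} We have
\[
\frac1{1\mp ia_j}=\frac{1+u_j^{\pm1}}2,\qquad\frac1{a_j-a_k}=\frac{i(1+u_j)(1+u_k)}{2(u_j-u_k)} .
\]
Hence the operators $W_n^{-1}D_jW_n$ and $V^{-1}D_jV$ preserve trigonometric polynomials, and they depend polynomially on $s,s'$. They also act continuously on smooth functions on the torus $|u_1|=\dots=|u_n|=1$.

Let $g=QW_n$, with $Q$ as in Lemma \ref{l:rat}, and put $U_g(b)=\int F(a,b)g(a)\,m(\dd a)$. We claim that
\begin{equation}\label{claim}
U_g\ \hbox{is symmetric},\qquad U_{q(-D)g}=q(D)U_g .
\end{equation}

Suppose first that $s,s'$ are positive integers. Then $F=\M_{a,b}e^\sigma$ is a polynomial, symmetric in $b$. It satisfies $q(D)_aF=q(D)_bF$, because both operators multiply the right side of (\ref{def}) by $q(x)$. The Dunkl operators do not increase the maximal degree in a single variable. So all integrands met in moving $q(-D)$ from $g$ to $F$ are $O(\prod(1+a_j^2)^{-1})$, including the density of $m$. Integration by parts is therefore legitimate, and (\ref{claim}) follows.

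By Lemma \ref{l:rat}, after division by $CV$ both assertions of (\ref{claim}) are identities between rational functions of $(s,s')$. They hold at all pairs of positive integers, so they hold identically. The values of $s,s'$ in the present lemma are not real and hence are not poles. This proves (\ref{claim}).

For these values $|F|\le1$ and $W_n\in L^1(m)$. Multiplying (\ref{claim}) by $h$ and integrating by parts in $b$, we obtain (\ref{wave}) for $g=QW_n$, with $q(-D)$ in place of $q(D)$. This change is immaterial, since $q$ is arbitrary.

Finally, if $g\in\Sch$, then $g/W_n$ is a smooth symmetric function on the torus. We approximate it in $C^\infty$ by symmetric trigonometric polynomials $Q$. Then $QW_n\to g$ and $q(D)(QW_n)\to q(D)g$ in $L^1(m)$, and all assertions pass to the limit. $\blacksquare$

\medskip
\textit{Proof of Theorem \ref{th:1}.} Take $s,s'$ as in Lemma \ref{l:wave}. If $b=0$, then Proposition \ref{pr:step} gives $\Pi=e(a)$ and $\nu=\#\{a_i<0\}$. Thus $F(a,0)$ equals
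\[
f(a)=|e(a)|^\sigma e^{i\pi(s-s')\#\{a_i<0\}} .
\]
Let $g=q_1(D)\phi_1$ and $h=q_2(D)\phi_1$, where $q_1,q_2$ are symmetric polynomials, and put $q=q_1q_2$. Then $g*h=q(D)\phi_2$. By (\ref{wave}),
\[
\langle F,g\otimes h\rangle=\langle F,q(D)\phi_1\otimes\phi_1\rangle .
\]
Since $\partial_t\phi_t=\frac12\sum D_j^2\phi_t$, relation (\ref{wave}) also shows that $\langle F,q(D)\phi_{2-t}\otimes\phi_t\rangle$ is independent of $t\in(0,1]$. Let $t\to0$. Then $\phi_tm$ tends to the unit mass at the origin, and the continuity in Lemma \ref{l:wave} gives
\begin{equation}\label{main}
\langle F,g\otimes h\rangle=\int f\,(g*h)\,\dd m .
\end{equation}
The transforms of our functions $g$ are all the symmetric polynomials multiplied by $e^{-|x|^2/2}$, and these are dense in $\Sch$. Hence (\ref{main}) holds for all $g,h\in\Sch$. By continuity it also holds for $\sigma=0$.

The two sides of (\ref{main}) are the Fourier transforms of two finite measures on $\R\times\mathbb Z$, namely the distributions of $(\log|\Pi|,\nu)$ and of $(\log|e(c)|,\#\{c_i<0\})$. So these measures coincide. The sign of the product is determined by the number of negative factors. This proves (i) for $z=0$, and a translation of $h$ gives it for all $z$. By Lemma \ref{l:wave} the order of the entries of $b$ plays no role.

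The condition $c_{(k)}<z$ means that $\#\{c_i<z\}\ge k$. By (i) and (\ref{count}), the two measures in (ii) have the same distribution function for almost all $z$. This proves (ii).

Apply (ii) to $\psi(x)=x^j$, which is allowed by dominated convergence, and sum over $k$. By (\ref{two}), the two sides of (iii) have the same integral against every $g\otimes h$. Both are symmetric in $a$ and in $b$, and continuous by (\ref{lip}). Hence they are equal. $\blacksquare$

\section{Convergence with Probability 1}

Let $d(\cdot,\cdot)$ be the supremum distance between distribution functions, and let $\mu_a$ be the normalized counting measure of $a$. Theorem \ref{th:1}(iii) shows that $\rho_{a,b}=\rho_{b,a}$. Together with (\ref{shift}) and (\ref{count}), this gives
\begin{equation}\label{contr}
d(\rho_{a,b},\rho_{\tilde a,\tilde b})\le d(\mu_a,\mu_{\tilde a})+d(\mu_b,\mu_{\tilde b}).
\end{equation}
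To include equal entries, add $\varepsilon i$ to the $i$-th smallest entry of each vector and let $\varepsilon\to0$. By (\ref{lip}), we may assume in the rest of this section that the entries of $a$ are distinct.

\begin{lemma}\label{l:gen}
Let $|a_i|,|b_i|\le R$ and $z>2R$, and put $\Lambda=\log|\Pi(a,b-z)|$. Then
\begin{equation}\label{gen}
\begin{gathered}
\E\Lambda=n\int\log(z-x)\,\rho_{a,b}(\dd x),\qquad \E e^{\Lambda}=\M_{a,b}\prod_i(z-c_i),\\
\E e^{-\theta\Lambda}=\E(z-X_a-X_b)^{-n\theta},
\end{gathered}
\end{equation}
where $X_a$ and $X_b$ are independent. Moreover, for a constant $C$ depending only on $R$ and $z$,
\begin{equation}\label{azuma}
0\le\log\E e^{-\theta\Lambda}+\theta\,\E\Lambda\le Cn\theta^2 .
\end{equation}
\end{lemma}

\textit{Proof.} The step (\ref{step}), with $b-z$ in place of $b$, also makes sense for complex $a$ and $z$. Suppose that $a$ lies in the disc $|x|<R'$, where $R'>R$, and that $|z|>R+R'$. The map $x\mapsto(x+b-z)^{-1}$ sends this disc onto a disc. By Proposition \ref{pr:step}(i) and the Gauss--Lucas argument, $a'$ lies in the disc $|x|<R'$ as well. Also, $|1+p/z|\le(R+R')/|z|<1$.

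Put $\Lambda_0=\sum\log(-p/z)$, where the sum is over the pivots. By induction on $n$, the expectation $\E e^{s\Lambda_0}$ is holomorphic in $(a,z)$ and symmetric in $a$. Here we use that a symmetric holomorphic function of the roots of a polynomial is holomorphic in its coefficients. Since $\Lambda_0=O(1/z)$, the coefficients of the expansion of $\E e^{s\Lambda_0}$ in powers of $1/z$ are polynomials in $s$. By Lemma \ref{l:int},
\[
\E e^{s\Lambda_0}=\M_{a,b}\prod_i(1-c_i/z)^s
\]
for positive integers $s$. Hence this holds for all $s$, as an identity of power series in $1/z$, convergent for $|z|>2R$.

The derivative at $s=0$ and Theorem \ref{th:1}(iii) give the first formula in (\ref{gen}). The value $s=1$ gives the second. For the third, take $s=-\theta$ and use (\ref{MK}). We need in addition the relation $\M_{a,b}\E X_c^j=\E(X_a+X_b)^j$, which is (\ref{def}) at $(x,0,\dots,0)$.

The lower bound in (\ref{azuma}) is Jensen's inequality. For the upper bound, reveal the steps one at a time. The conditional expectation of the remaining part of $\Lambda$ is given by the first formula in (\ref{gen}), applied to the current spectrum. Any two outcomes of a step interlace the preceding spectrum, so their counting functions differ by at most one. By (\ref{contr}), the corresponding conditional expectations differ by at most the variation of $\log(z-x)$ on $[-2R,2R]$. The same bound holds for the two values of $\log|p|$. Thus the martingale increments are bounded by a constant, and the Azuma--Hoeffding inequality gives (\ref{azuma}). $\blacksquare$

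\medskip
\textit{Proof of Theorem \ref{th:2}.} We omit the index $n$ of $a$, $b$ and $\theta$, and write $\gamma_n=n\theta$ and $\rho_n=\rho_{a,b}$.

By (\ref{K}), any two outcomes of one step have functions $K'$ that differ by at most one. By Lemma \ref{l:mon}, as in (\ref{shift}), the conditional expectations of $\nu$ then differ by at most one. Hence, for all $\beta$ and $z$,
\begin{equation}\label{conc}
\mathbf P\{|\nu(a,b-z)-\E\nu(a,b-z)|\ge t\}\le2e^{-2t^2/n}.
\end{equation}
By (\ref{count}) and the Borel--Cantelli lemma, it suffices to prove that $\rho_n$ converges weakly to the stated limit.

Assume first that $|a_i|,|b_i|\le R$ for all $n$. Put $L_n(z)=\int\log(z-x)\,\rho_n(\dd x)$. The $\rho_n$ are probability measures on $[-2R,2R]$, so it suffices to find the limit of $L_n(z)$ for large $z$.

\smallskip
(a) Let $\gamma<\infty$, so that $\theta\to0$. Lemma \ref{l:gen} gives
\begin{equation}\label{Ln}
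L_n(z)=-\gamma_n^{-1}\log\E(z-X_a-X_b)^{-\gamma_n}+O(\theta).
\end{equation}
If $\gamma>0$, then (\ref{MK}) shows that the moments of $X_a$ and $X_b$ converge. The limits $Y_1,Y_2$ satisfy the first line of (\ref{sys}). By (\ref{Ln}), every limit point of $\rho_n$ satisfies the second line. Expansion in $1/z$ shows that the system determines all moments of $Y_1$, $Y_2$ and $N$.

If $\gamma=0$, then (\ref{MK}) shows that the laws of $X_a$ and $X_b$ converge to $N_1$ and $N_2$. In this case (\ref{Ln}) gives the classical convolution.

\smallskip
(b) Let $\gamma=\infty$. Denote by $N$ the free convolution of $N_1$ and $N_2$, and put $L(z)=\int\log(z-x)\,N(\dd x)$. By Jensen's inequality and (\ref{gen}),
\begin{equation}\label{sand}
-\gamma_n^{-1}\log\E(z-X_a-X_b)^{-\gamma_n}\le L_n(z)\le n^{-1}\log\M_{a,b}\prod_i(z-c_i).
\end{equation}
The polynomial on the right does not depend on $\theta$ and is the finite free convolution \cite{GM,MSS}. Its zeros lie in $[-2R,2R]$, and their distribution converges to $N$ \cite{AP}. So the right side tends to $L(z)$.

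To treat the left side, define for a probability measure $\mu$ on $[-2R,2R]$
\[
T_\mu(t)=\inf_{\omega>2R}\Big\{t\omega-1-\log t-\int\log(\omega-x)\,\mu(\dd x)\Big\}.
\]
For $0<t\le t_0=t_0(R)$, the infimum is attained where $\int(\omega-x)^{-1}\mu(\dd x)=t$. Thus $T_\mu(0+)=0$, and $T_\mu'(t)=\omega-1/t$ is the $R$-transform of $\mu$. Since $R$-transforms add, $T_{\mu_a}+T_{\mu_b}\to T_N$ uniformly on $(0,t_0]$.

The inequality $e^{-u}\le(eu)^{-1}$, with $u=t(\omega-X_a)$, and (\ref{MK}) give
\[
\E e^{\gamma_ntX_a}\le e^{\gamma_nT_{\mu_a}(t)} .
\]
We also have the trivial bound $e^{\gamma_ntR}$. We insert the first bound for $t\le t_0$, and the second for $t>t_0$, in
\[
\E(z-X_a-X_b)^{-\gamma_n}=\frac{\gamma_n^{\gamma_n}}{\Gamma(\gamma_n)}\int_0^\infty t^{\gamma_n-1}e^{-\gamma_ntz}\,\E e^{\gamma_ntX_a}\,\E e^{\gamma_ntX_b}\,\dd t .
\]
By Laplace's method, the upper limit of $\gamma_n^{-1}$ times the logarithm of this quantity is at most the larger of
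\[
\sup_{t\le t_0}\{1+\log t-tz+T_N(t)\},\qquad\sup_{t>t_0}\{1+\log t-t(z-2R)\}.
\]
The first is at most $-L(z)$, as we see by taking $\omega=z$ in the definition of $T_N$. The second is less than $-L(z)$ for large $z$. Hence $L_n(z)\to L(z)$ by (\ref{sand}).

\smallskip
(c) In the general case, replace the entries of $a$ and $b$ outside $[-R,R]$ by $\pm R$. By (\ref{contr}) this changes $\rho_n$, in the distance $d$, by at most
\[
N_1\{|x|\ge R\}+N_2\{|x|\ge R\}+o(1).
\]
For each $R$ the truncated sequence converges by (a) and (b). Letting $R\to\infty$, we conclude that $\rho_n$ converges to a probability measure, which is the limit of the convolutions of the truncated measures. For $\gamma=0$ and $\gamma=\infty$ it is the classical and the free convolution respectively, since both are weakly continuous (see \cite{BV} for the latter). $\blacksquare$

\section{Properties of the Limiting Measure}

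In this section $0<\gamma<\infty$ and $N=N_1\boxplus_\gamma N_2$.

\medskip
(i) \textit{The operation $\boxplus_\gamma$ is commutative, associative and monotone for the stochastic order, and}
\begin{equation}\label{dN}
d(N_1\boxplus_\gamma N_2,\tilde N_1\boxplus_\gamma\tilde N_2)\le d(N_1,\tilde N_1)+d(N_2,\tilde N_2).
\end{equation}

\textit{Proof.} Take the entries of $a^{(n)}$ and $b^{(n)}$ to be quantiles of the given measures. Then Lemma \ref{l:mon} gives monotonicity, and (\ref{contr}) gives (\ref{dN}). Commutativity and associativity follow from (\ref{sys}) for compact supports, and from (\ref{dN}) in general.

\medskip
(ii) \textit{If $N_1$ has a density bounded by $M$, then so does $N$.}

\textit{Proof.} The hypothesis means that the distance $d$ between $N_1$ and its translate by $t$ is at most $M|t|$. The convolution commutes with translations, so (\ref{dN}) gives the same bound for $N$.

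\medskip
(iii) \textit{If $N_1$ and $N_2$ have compact supports with convex hulls $[l_1,r_1]$ and $[l_2,r_2]$, then the convex hull of the support of $N$ is exactly $[l_1+l_2,r_1+r_2]$.}

\textit{Proof.} With positive probability, a Dirichlet process gives mass arbitrarily close to one to any prescribed interval of positive base measure. So the support of its mean has the same convex hull as the support of the base measure. Apply this to $Y_1$, $Y_2$ and $Y_1+Y_2$.

For the free convolution only an inclusion holds, and it is usually strict \cite{PV}.

\medskip
(iv) \textit{Example.} Let $N_1=N_2=(\delta_0+\delta_1)/2$ and $\gamma=2$. Then $Y_1$ and $Y_2$ are uniform on $[0,1]$, and
\[
\E(z-Y_1-Y_2)^{-2}=\log\frac{(z-1)^2}{z(z-2)} .
\]
Taking the argument of the boundary values in (\ref{sys}), we find that $N$ has the density
\[
\frac1{|t|(1-t^2)}\Big(\pi^2+\log^2\frac{t^2}{1-t^2}\Big)^{-1},\qquad t=\lambda-1\in(-1,1).
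\]
For $\gamma=0$ the result is the binomial law, and for $\gamma=\infty$ it is the arcsine law.

\section{Discussion}

1. The full positivity conjecture remains open. Theorem \ref{th:1} describes the counting function and the characteristic polynomial of the sum at one arbitrary real point $z$. At two points, elimination produces a pair of Schur complements whose relative position matters, and their spectra no longer form a Markov chain. The coupling of Lemma \ref{l:mon} was chosen for its monotonicity, and there is no reason for it to reproduce the correlations between eigenvalues.

\medskip
2. Several ingredients of the proof have earlier counterparts. The step (\ref{step}) is a M\"obius transform of the Dixon--Anderson corner kernel \cite{An,FR}. With equal weights it is Laguerre's polar derivative, on which the classical proof of Grace's apolarity theorem rests. The recursion in Lemma \ref{l:int} is close in form to the branching rule for Rains' interpolation kernel \cite{Ra}. For $b=0$, the factorization in Lemma \ref{l:rat} is of the type found by Neretin \cite{Ne} and by Bourgade, Nikeghbali and Rouault \cite{BNR}. Powers of the determinant on the positive cone were studied in the Dunkl setting by R\"osler \cite{R20}. What is added here is the control of all signatures, the identity (\ref{main}), and the monotone coupling.

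\medskip
3. The positivity statement in Theorem \ref{th:2} has a multiplicative relative in geometric function theory. Ruscheweyh \cite{Ru} proved that prestarlike functions of a given order are closed under the Hadamard product. For the order $1-\gamma/2$ this says that the analogue of system (\ref{sys}) on the unit circle has a non-negative solution. A rescaling of that theorem may well give a second proof of the positivity of $\boxplus_\gamma$. It gives no information on the sum for finite $n$, which is the subject of Theorem \ref{th:1}.

\end{document}
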